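\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cN}{\mathcal N}
\newcommand{\g}{\mathfrak g}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title[Non-zero exponents over systems with positive entropy]{Non-zero Lyapunov exponents for cocycles over systems with positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any ergodic measure of positive entropy of a $C^{1+\beta}$ diffeomorphism, the $SL(2,\R)$ cocycles with a positive Lyapunov exponent contain an open and dense set, in every H\"older and $C^r$ topology. Thus, for these cocycles, positive entropy can replace both hyperbolicity and local product structure in Viana's theorem. The result extends to symplectic and pseudo-unitary cocycles of any dimension, and it fails for some fully supported hyperbolic measures of zero entropy. The proof rests on a dichotomy given by the invariance principle. As a by-product, the Lyapunov exponent of a non-deterministic ergodic Schr\"odinger operator is continuous at almost every energy.
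\end{abstract}

\maketitle

\section{Introduction}

Lyapunov exponents measure the growth of products of matrices along the orbits of a dynamical system. Since the work of H. Furstenberg \cite{F} on independent products, one expects that a typical cocycle over a chaotic system has a positive exponent. Some regularity is necessary, because J. Bochi \cite{Bo} showed that a generic continuous $SL(2,\R)$ cocycle is uniformly hyperbolic or has zero exponents.

For H\"older cocycles the basic result is due to M. Viana \cite{V}, after his work with C. Bonatti and X. G\'omez-Mont \cite{BGV}. If a non-atomic ergodic measure is hyperbolic and has local product structure, then the cocycles with a positive exponent contain an open and dense set. This leaves open whether the product structure, and hyperbolicity itself, are really needed. That is the problem treated here.

The later results are of two kinds. Those giving open and dense sets ask for a special structure in the base. Viana's theorem was extended to other groups in \cite{BBC}, and criteria for simple spectrum were given in \cite{BPV,MOP}, always for measures with some form of product structure. Fiber bunched cocycles over certain partially hyperbolic maps were treated by A. Avila, J. Santamaria and Viana \cite{ASV} and by M. Poletti \cite{P}. On the other hand, Avila \cite{A} for $SL(2,\R)$, and D. Xu \cite{X} for the symplectic groups, allow any non-periodic ergodic base, but obtain density without openness. As far as we know, generic positivity was open even for a general measure of positive entropy on a horseshoe.

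Throughout, $f:M\to M$ is a $C^{1+\beta}$ diffeomorphism of a closed manifold and $0<r\le\infty$. We also allow $f$ to be a two-sided subshift on finitely many symbols, with the metric $2^{-\min\{|n|:x_n\ne y_n\}}$; then $0<r\le1$ and $C^r$ means $r$-H\"older. The group $G$ is $SU(p,q)$ with $p,q\ge1$, or $Sp(2p,\R)$, in which case we put $q=p$. This includes $SL(2,\R)=Sp(2,\R)$. The exponents of a cocycle $A:M\to G$ with respect to an ergodic measure $\mu$ are $\lambda_1(A)\ge\dots\ge\lambda_d(A)$, where $d=p+q$.

Let $\alpha=\min\{r,1\}$. Let $\chi$ be the smallest modulus of a negative exponent of $Df$ for $\mu$, or $\chi=\log2$ for a subshift. We call $A$ \emph{bunched} if $\lambda_1(A)-\lambda_d(A)<\alpha\chi$. This is an open condition.

\begin{theorem}\label{main}
Let $\mu$ be any ergodic measure with $h_\mu(f)>0$. Then
\begin{enumerate}
\item the cocycles with $\lambda_1>0$ contain an open and dense subset of $C^r(M,G)$;
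\item the cocycles with $\lambda_p>\lambda_{p+1}$ contain an open and dense subset of the bunched ones.
\end{enumerate}
\end{theorem}

There is no bunching assumption in the first item. For symplectic cocycles, the inequality in the second item says that all the exponents are non-zero. The measures in Viana's theorem have positive entropy, so for these groups the first item contains the open and dense statements of \cite{V,BBC}. We do not treat $SL(d,\R)$ with $d\ge3$ or $SL(d,\C)$, and we do not claim that the exceptional set has infinite codimension.

The plan of the proof comes from the work of F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi and R. Ures \cite{HHTU} on entropy maximizing measures. They use the invariance principle of F. Ledrappier \cite{L} and Avila--Viana \cite{AV} (see also the survey \cite{L2}) to obtain a dichotomy. If the center exponents vanish, or only tend to zero, a holonomy invariant object appears and the system is rigid. A perturbation destroys the rigidity, and so the exponents are non-zero on an open and dense set.

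In that argument, product structure and accessibility turn an identity valid almost everywhere into a property that can be perturbed. We have neither, and use analytic continuation instead. It carries the identity to a complex cocycle with a dominated splitting. There the invariant section is continuous and a local perturbation can move it. The complex rotations used for this come from M. Herman \cite{H} and from Kotani theory \cite{K}, as developed in \cite{AK,A,X}. Kotani theory and the invariance principle were combined before, in a different way, in \cite{P}.

The entropy assumption cannot be replaced by hyperbolicity.

\begin{theorem}\label{zero}
Let $f$ be a hyperbolic automorphism of $\mathbb T^2$ and $r\in\{1,2,\dots,\infty\}$. There is a non-atomic, fully supported, ergodic measure for which the cocycles with $\lambda_1=0$ are residual in the open set
$$\mathcal E=\{A\in C^r(\mathbb T^2,SL(2,\R)):|\operatorname{tr}A(0)|<2\}.$$
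\end{theorem}

The dichotomy also applies to Schr\"odinger operators. A stationary process $(x_n)_{n\in\mathbb Z}$ is \emph{non-deterministic} if $x_{-1}$ is not almost surely a measurable function of $(x_n)_{n\ge0}$. S. Kotani's theorem \cite{K} says that such a potential has a positive exponent at almost every energy. We add continuity.

\begin{theorem}\label{schr}
For a bounded, ergodic, non-deterministic potential on $\mathbb Z$, the Lyapunov exponent is positive and continuous at Lebesgue almost every energy. In particular, the closure of its set of zeros has Lebesgue measure zero.
\end{theorem}

Finally, we recover the pairs of maximizing measures of \cite{HHTU} for projective circle extensions of a base that need not be hyperbolic.

\begin{corollary}\label{twin}
Suppose that $f$ has positive topological entropy and exactly $k$ ergodic entropy maximizing measures, $1\le k<\infty$. For $A$ in an open and dense subset of $C^r(M,SL(2,\R))$, the map $(x,[v])\mapsto(f(x),[A(x)v])$ of $M\times\R P^1$ has exactly $2k$ such measures. Half of them have negative fiber exponent and half have positive fiber exponent.
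\end{corollary}

Section \ref{prelim} fixes the notation and contains the two consequences of positive entropy that we need. Section \ref{holonomy} deals with holonomies and the invariance principle, and Section \ref{dichotomy} with the dichotomy. The analytic continuation is done in Section \ref{complex}. In Section \ref{break} we make the perturbation and complete the proof of Theorem \ref{main}. The remaining statements are proved in Section \ref{others}, and Section \ref{questions} lists some open questions.

\section{Dynamic preliminaries}\label{prelim}

Until the end of Section \ref{break}, $\mu$ is ergodic and $h_\mu(f)>0$.

\subsection{Lyapunov exponents}
For a continuous $B:M\to SL(d,\C)$ write $B^n(x)=B(f^{n-1}x)\cdots B(x)$ and
$$L_k(B)=\lambda_1(B)+\dots+\lambda_k(B)=\inf_n\frac1n\int\log\|\wedge^kB^n\|\,d\mu .$$
Thus $L_0=L_d=0$. Each $L_k$ is upper semicontinuous for uniform convergence, and subharmonic along holomorphic one-parameter families.

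We denote the Oseledets spaces by $O^\lambda_x$. The vectors with forward growth rate at most $\lambda$, respectively less than $\lambda$, form the spaces $F^{\le\lambda}_x$ and $F^{<\lambda}_x$. For a $k$-dimensional subspace $E$ and a matrix $g$, let $J(g,E)$ be the logarithm of the norm of $\wedge^kg$ on the line $\wedge^kE$. A measurable invariant subbundle $E$ is the sum of its intersections with the Oseledets spaces, and
$$\int J(B(x),E(x))\,d\mu=\sum_\lambda\lambda\dim(E\cap O^\lambda).$$
We say that a $p$-dimensional invariant subbundle is \emph{maximal} if this number equals $L_p(B)$.

\subsection{The groups}
The group $SU(p,q)$ preserves the form $|u|^2-|v|^2$ on $\C^p\oplus\C^q$. In this case let $G_\C=SL(d,\C)$, and let $Y^+$ and $Y^-$ be the Grassmannians of $p$-planes and of $q$-planes in $\C^d$.

The Cayley transform identifies $Sp(2p,\R)$ with $SU(p,p)\cap Sp(2p,\C)$, where $\C^p\oplus0$ and $0\oplus\C^p$ are Lagrangian. In this case let $G_\C=Sp(2p,\C)$, and let $Y^+=Y^-$ be the complex Lagrangian Grassmannian.

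In both cases $Y^\pm$ are irreducible projective varieties on which $G_\C$ acts transitively. The Lie algebra $\g_\C$ of $G_\C$ is the complexification of the Lie algebra $\g$ of $G$.

Fix $N=1+\dim_\C Y^-$. A tuple $(E_1,\dots,E_N)\in(Y^+)^N$ is \emph{special} if some $\Lambda\in Y^-$ satisfies $\Lambda\cap E_i\ne0$ for every $i$. For each $\Lambda$, the condition $\Lambda\cap E\neq0$ defines a proper subvariety of $Y^+$. Hence the special tuples form a $G_\C$-invariant closed algebraic set of dimension at most
$$\dim Y^-+N(\dim Y^+-1)<N\dim Y^+.$$
In particular this set is nowhere dense. If $d=2$ then $N=2$, and a pair is special exactly when $E_1=E_2$.

\subsection{Stable partitions}

\begin{lemma}\label{partition}
Let $0<\tau<\chi$. There are a measurable partition $\xi$ of an invariant set of full measure and a measurable function $\ell\ge1$, constant on the elements of $\xi$, such that
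\begin{enumerate}
\item $f(\xi(x))\subset\xi(fx)$;
\item $\diam f^n(\xi(x))\le\ell(x)e^{-\tau n}$ for all $n\ge0$;
\item the conditional measures $\mu_x$ of $\mu$ on $\xi(x)$ are non-atomic.
\end{enumerate}
\end{lemma}

\begin{proof}
For a subshift let $\xi(x)=\{y:y_n=x_n\text{ for all }n\ge0\}$. For a diffeomorphism take the Ledrappier--Strelcyn partition \cite{LS}, whose elements are relatively compact pieces of Pesin stable manifolds. In both cases (1) and (2) hold, and $H_\mu(f\xi\,|\,\xi)=h_\mu(f)$. For diffeomorphisms this equality is due to Ledrappier and L.-S. Young \cite{LY}; see \cite{Br} for the $C^{1+\beta}$ case.

Let $w(x)=\mu_x(\{x\})$. Transitivity of conditional measures gives
$$w(fx)=w(x)\,\mu_{fx}(f(\xi(x)))\le w(x).$$
So $w$ is constant almost everywhere. If the constant were positive we would have $f\xi=\xi$ mod $0$, and the entropy would vanish.
\end{proof}

Let $\mu^{(k)}=\int(\mu_x)^k\,d\mu(x)$ be the law of $k$ points chosen independently in the same element of $\xi$. By Rokhlin's theorem and (3), $\xi$ is isomorphic mod $0$ to the partition of $(M/\xi)\times[0,1]$ into vertical intervals. So there is a measurable map $\sigma$, constant on the elements of $\xi$, with $\sigma(x)\in\xi(x)$. It can be chosen with values in any given set of full measure.

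\subsection{Recurrence}

\begin{lemma}\label{recurrence}
For $\mu^{(N)}$-almost every $(y_1,\dots,y_N)$, the orbits of the $y_i$ are infinite and pairwise disjoint, and for all $i,j$
$$\lim_{n\to+\infty}\frac1n\log\dist(f^ny_i,f^{-1}y_j)=0 .$$
\end{lemma}

\begin{proof}
The first assertion holds because $\mu$ and the $\mu_x$ are non-atomic. Since $\dist(f^ny_i,f^ny_j)$ decays exponentially, for the second it suffices to prove that $\frac1n\log\dist(f^nx,x)\to0$ for $\mu$-almost every $x$.

Take a finite partition $\mathcal P$ with $h_\mu(f,\mathcal P)>0$ such that the points within distance $\rho$ of an element other than their own have measure $O(\rho)$. One may use cylinders, or small balls with Lebesgue typical radii. Let $e^c$ be a Lipschitz constant for $f$, and $0<\varepsilon<c$. By the Borel--Cantelli lemma, for almost every $x$ and all large $n$, the closed ball of radius $e^{-\varepsilon n/2}$ about $f^jx$ is contained in $\mathcal P(f^jx)$ for $0\le j\le n$.

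Suppose that $\dist(f^nx,x)\le e^{-\varepsilon n}$ for such an $n$. Then $x$ and $f^nx$ have the same $\mathcal P$-name of length $k=\lfloor\varepsilon n/2c\rfloor$. By the Ornstein--Weiss theorem \cite{OW}, the first repetition time $t_k(x)$ of this name satisfies $\frac1k\log t_k(x)\to h_\mu(f,\mathcal P)>0$ almost everywhere. So there are only finitely many such $n$.
\end{proof}

\section{Holonomies and the invariance principle}\label{holonomy}

Fix a bunched $A\in C^r(M,G)$. Choose $\tau<\chi$, $a>\lambda_1(A)$ and $b>-\lambda_d(A)$ with $\gamma:=\alpha\tau-a-b>0$, and take $\xi$ from Lemma \ref{partition}.

\subsection{Holonomies}
We follow Viana's construction \cite{V}. Choose $n_0$ such that
$$\frac1{n_0}\int\log\|A^{n_0}\|\,d\mu<a,\qquad\frac1{n_0}\int\log\|(A^{n_0})^{-1}\|\,d\mu<b .$$
Given $\varepsilon>0$, let $\cN$ be a small neighborhood of $A$ in $C^0(M,G_\C)$. Cut a product into blocks of length $n_0$ and average over the $n_0$ possible offsets. This gives, for all $B\in\cN$,
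$$\log\|B^n(x)\|\le C+\varepsilon n+\frac1{n_0}\sum_{j<n}\log\|A^{n_0}(f^jx)\|,$$
and a similar bound for the inverses. If $\varepsilon$ is small, Birkhoff's theorem shows that
$$K(x)=\sup_{n\ge0,\;B\in\cN}\max\{e^{-an}\|B^n(x)\|,\ e^{-bn}\|B^n(x)^{-1}\|\}$$
is finite almost everywhere. The ratio $K(fx)/K(x)$ is bounded away from $0$ and $\infty$, so $\frac1n\log K(f^nx)\to0$ almost everywhere. We restrict $\xi$ to the invariant set where these properties hold.

Let $B\in\cN$ be $\alpha$-H\"older with constant $|B|_\alpha$, and let $y\in\xi(x)$. Put $H_n=B^n(y)^{-1}B^n(x)$. Then
$$H_{n+1}-H_n=B^{n+1}(y)^{-1}\,[B(f^nx)-B(f^ny)]\,B^n(x).$$
Hence $H_n$ converges to some $H^B_{x,y}\in G_\C$, and
\begin{equation}\label{tail}
\|H^B_{x,y}-B^n(y)^{-1}B^n(x)\|\le C\,|B|_\alpha\,K(x)K(y)\,\ell(x)^\alpha e^{-\gamma n}
\end{equation}
for all $n\geq0$. It will be important that $\cN$ is a $C^0$ neighborhood and that $C$ and $K$ do not depend on $B$. We drop the superscript when $B$ is clear. From the definition,
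$$H_{y,z}H_{x,y}=H_{x,z},\qquad H_{fx,fy}B(x)=B(y)H_{x,y}.$$
By \eqref{tail}, $H^B_{x,y}$ is continuous in $B$ for the $C^\alpha$ topology, and holomorphic along holomorphic families in $C^\alpha$.

The same estimate applies to the pair $(f^kx,f^ky)$, with $n=0$ and with $\ell(x)e^{-\tau k}$ in place of $\ell$. It gives $H_{f^kx,f^ky}\to\mathrm{id}$ as $k\to\infty$. So holonomies preserve forward growth rates, and hence the spaces $F^{\le\lambda}$ and $F^{<\lambda}$.

\subsection{Invariant families}
A measurable family $(m_x)$ of probabilities on a Grassmannian is \emph{invariant} if $B(x)_*m_x=m_{fx}$ almost everywhere. It is \emph{$s$-invariant} if $(H_{x,y})_*m_x=m_y$ for $\mu^{(2)}$-almost every $(x,y)$. Equivalently, $\tilde m_x=(H_{x,\sigma(x)})_*m_x$ is $\xi$-measurable mod $0$. We use the invariance principle in its linear form.

\begin{theorem}[Ledrappier \cite{L}; see also {\cite[Section 3]{V}}]\label{ledrappier}
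Let $T$ be an automorphism of a Lebesgue probability space. Let $\mathcal B$ be a $\sigma$-algebra such that $T^{-1}\mathcal B\subset\mathcal B$ and the $T^n\mathcal B$ generate. Let $\mathcal A$ be a $\mathcal B$-measurable cocycle of invertible complex matrices, with $\log\|\mathcal A^{\pm1}\|$ integrable and all exponents equal. Then every invariant family of probabilities on projective space is $\mathcal B$-measurable mod $0$.
\end{theorem}

\begin{lemma}\label{IP}
Let $B\in\cN$ be $\alpha$-H\"older, let $\lambda$ be one of its exponents, and put $Q_x=F_x^{\le\lambda}/F_x^{<\lambda}$. Every invariant family of probabilities on the Grassmannians of $k$-planes of $Q_x$ is $s$-invariant.
\end{lemma}

\begin{proof}
Take $\sigma$ with values in the Oseledets regular points. For large $t$ let
$$S=\{x:\ell(x)\le t,\ K(\sigma(x))\le t\}.$$
This is a union of elements of $\xi$. So the first return time $n(x)$ to $S$ is constant on them, and the return map $T$ satisfies $T(\xi(x))\subset\xi(Tx)$. The elements of $T^j(\xi|_S)$ have diameter at most $te^{-\tau j}$. Thus the $\sigma$-algebra of $\xi|_S$ satisfies the hypotheses of Theorem \ref{ledrappier}.

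Give $Q$ the quotient norm. Choose a measurable orthonormal frame of $Q_{\sigma(x)}$ and carry it to $Q_x$ by the holonomy. In these frames the return cocycle is induced by
$$H_{Tx,\sigma(Tx)}\,B^{n(x)}(x)\,H_{\sigma(x),x}=H_{f^{n(x)}\sigma(x),\,\sigma(Tx)}\,B^{n(x)}(\sigma(x)),$$
which is constant on the elements of $\xi$. We have $K(f^{n(x)}\sigma(x))\le tC^{n(x)}$. By \eqref{tail}, the logarithms of the norms of this map and of its inverse are $O(n(x))$. They are therefore integrable, by Kac's lemma.

This cocycle is measurably conjugate to the return cocycle of $B$ on $Q$, so it has a single exponent. Apply Theorem \ref{ledrappier} to its $k$-th exterior power. We get $s$-invariance on $S$, and we let $t\to\infty$.
\end{proof}

We identify a family on $Y^-$ with a probability on $M\times Y^-$ that projects to $\mu$.

\begin{lemma}\label{closed}
Let $B_k\to B$ in $\cN$ in the $C^\alpha$ topology. Let $m^k$ be an invariant and $s$-invariant family on $Y^-$ for $B_k$. If $m^k\to m$ in the weak$^*$ topology, then $m$ is invariant and $s$-invariant for $B$.
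\end{lemma}

\begin{proof}
Invariance follows from uniform convergence. Since the projection to $M$ is fixed, Lusin's theorem gives $\int\psi\,dm^k\to\int\psi\,dm$ for every bounded $\psi(x,\Lambda)$ that is measurable in $x$ and continuous in $\Lambda$. Also $H^{B_k}_{x,\sigma(x)}\to H^B_{x,\sigma(x)}$ for almost every $x$. By dominated convergence,
$$\int u(x)\,\tilde m^k_x(v)\,d\mu\longrightarrow\int u(x)\,\tilde m_x(v)\,d\mu$$
for $u\in L^\infty(\mu)$ and $v\in C^0(Y^-)$. The left side is zero when $u$ has zero conditional expectation with respect to $\xi$. So the right side is zero too, and $\tilde m_x$ is $\xi$-measurable.
\end{proof}

\section{Rigid sections and the dichotomy}\label{dichotomy}

Let $B\in\cN$ be $\alpha$-H\"older and let $E:M\to Y^+$ be a measurable invariant section. We say that $E$ is \emph{rigid} if the tuple
\begin{equation}\label{tuple}
\big(H_{y_i,y_1}E(y_i)\big)_{1\le i\le N}
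\end{equation}
is special for a set of $(y_1,\dots,y_N)$ of positive $\mu^{(N)}$-measure. Otherwise $E$ is \emph{free}. Carrying the subspaces to $\sigma(y_1)$ instead of $y_1$ gives the same notion.

\begin{proposition}\label{dich}
Suppose that $E$ is maximal. Then either $E$ is rigid, or $L_p$ is continuous at $B$ in $C^\alpha(M,G_\C)$ and $\lambda_p>\lambda_{p+1}$ on a neighborhood of $B$.
\end{proposition}

\begin{proof}
Assume that $E$ is free.

\smallskip
\noindent\emph{The gap at $B$.} Suppose that $\lambda_p(B)=\lambda_{p+1}(B)=\lambda$. Then $\dim F^{<\lambda}\le q-1$, and maximality gives $E\cap O^\lambda\ne0$. The image of $E\cap F^{\le\lambda}$ in $F^{\le\lambda}/F^{<\lambda}$ is an invariant subbundle. By Lemma \ref{IP} it is $s$-invariant.

Take a typical $(y_1,\dots,y_N)$ and a non-zero $v\in E(y_1)\cap O^\lambda_{y_1}$. Each space in \eqref{tuple} contains a vector congruent to $v$ modulo $F^{<\lambda}_{y_1}$. So all of them meet $W=F_{y_1}^{<\lambda}+\C v$ non-trivially, and $\dim W\le q$. In the symplectic case $\lambda=0$, and $W$ is isotropic because $F^{\le0}$ is the symplectic orthogonal of $F^{<0}$. In both cases $W$ is contained in some $\Lambda\in Y^-$. Thus almost every tuple is special, a contradiction.

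\smallskip
\noindent\emph{Continuity.} We use the argument of Furstenberg and Y. Kifer \cite{FK}, which appears with holonomies in \cite{AV,BBB}. Let $B_k\to B$. For the cocycle $B_k$ and $\lambda=\lambda_{p+1}(B_k)$, consider the compact sets
$$\{\Lambda\in Y^-:F_x^{<\lambda}\subset\Lambda\subset F_x^{\le\lambda}\}.$$
They are non-empty. Indeed $\dim F^{<\lambda}<q\le\dim F^{\le\lambda}$. In the symplectic case, either $\lambda<0$ and $F^{\le\lambda}$ is Lagrangian, or $\lambda=0$ and any Lagrangian containing $F^{<0}$ will do. These sets are measurable in $x$ and invariant, so they carry an invariant family $m^k$ (see \cite[Section 1.6]{Ar}). By Lemma \ref{IP}, $m^k$ is $s$-invariant. Moreover
$$\int J(B_k(x),\Lambda)\,dm^k=\lambda_{p+1}(B_k)+\dots+\lambda_d(B_k)=-L_p(B_k).$$
Pass to any subsequence along which $m^k\to m$. By Lemma \ref{closed}, $m$ is invariant and $s$-invariant for $B$. Also
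\begin{equation}\label{limit}
\int J(B(x),\Lambda)\,dm=-\lim L_p(B_k).
\end{equation}

We claim that $\Lambda\cap E(x)=0$ for $m$-almost every $(x,\Lambda)$. Let
$$g(x,\Lambda)=\mu_x\{y:\Lambda\cap H_{y,\sigma(x)}E(y)\ne0\}.$$
Since $\tilde m_x$ is $\xi$-measurable, the set where the claim fails has $m$-measure $\iint g\,d\tilde m_x\,d\mu$. For any $\Lambda$, the special tuples in $\xi(x)^N$ have $(\mu_x)^N$-measure at least $g(x,\Lambda)^N$. As $E$ is free, $g(x,\cdot)\equiv0$ for almost every $x$. This proves the claim.

Let $\Delta(x,\Lambda)$ be the modulus of the determinant of the matrix formed by orthonormal bases of $E(x)$ and $\Lambda$. It is positive $m$-almost everywhere. Since $\det B=1$,
$$J(B(x),E(x))+J(B(x),\Lambda)=\log\Delta(x,\Lambda)-\log\Delta(fx,B(x)\Lambda).$$
A bounded measurable coboundary has zero integral. By maximality of $E$, the left side of \eqref{limit} is therefore $-L_p(B)$. Hence $L_p(B_k)\to L_p(B)$.

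\smallskip
\noindent\emph{Persistence of the gap.} We have $\lambda_p-\lambda_{p+1}=2L_p-L_{p-1}-L_{p+1}$. This function is now lower semicontinuous at $B$, and it is positive there.
\end{proof}

\section{Complex rotations}\label{complex}

We have to approximate $A$ by cocycles with a free maximal section. In this section we reduce this to a problem about dominated complex cocycles.

\subsection{Attracting sections}
The $p$-planes on which $|u|^2-|v|^2$ is positive definite are the graphs of the linear maps $Z:\C^p\to\C^q$ with $\|Z\|<1$. They form a ball $\D$, which is preserved by $G$. For $z\in\C$ let
$$R_z=\begin{pmatrix}e^{-iqz}I_p&0\\0&e^{ipz}I_q\end{pmatrix}\in G_\C .$$
This matrix belongs to $G$ when $z$ is real, and it acts by $Z\mapsto e^{idz}Z$.

\begin{lemma}\label{attracting}
Let $B:M\to G_\C$ be continuous, and suppose that every $B(x)$ maps $\D$ into $\{\|Z\|\le\kappa\}$, where $\kappa<1$. Then
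$$Z_B(x)=\lim_{n\to\infty}B^n(f^{-n}x)\cdot0$$
exists, and the convergence is exponential with constants that depend only on $\kappa$. The graph $E_B$ of $Z_B$ is a maximal invariant section with values in $Y^+$.
\end{lemma}

\begin{proof}
By the Earle--Hamilton estimate \cite{EH}, a holomorphic map of $\D$ into $\{\|Z\|\le\kappa\}$ contracts the infinitesimal Carath\'eodory metric by a factor less than $1$ that depends only on $\kappa$. This gives the convergence and the invariance. The limit is in $Y^+$ because $Y^+$ is closed, $G_\C$-invariant, and contains $\C^p\oplus0$.

The derivative of the action of $B^n(x)$ at $E_B(x)$ is the induced map on $\operatorname{Hom}(E_B,\C^d/E_B)$, and its norm decays exponentially. So each exponent on $E_B$ exceeds each exponent on the quotient, and $E_B$ is maximal.
\end{proof}

By uniform convergence, $Z_B(x)$ is continuous in $(B,x)$ and holomorphic along holomorphic families.

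Fix $\eta>0$ small, and then $\delta>0$ much smaller. We require that the exponential map be a local diffeomorphism on the $\delta$-ball of $\g_\C$, and that for every continuous $\varphi:M\to\g_\C$ with $\|\varphi\|_0<\delta$:
\begin{enumerate}
\item $R_ze^\varphi A\in\cN$ whenever $|z|\le2\eta$;
\item $B_\varphi:=R_{i\eta}e^\varphi A$ satisfies the hypothesis of Lemma \ref{attracting}, with a fixed $\kappa$.
\end{enumerate}
The second condition can be met because $A(x)$ preserves the compact set $\overline\D$ and $R_{i\eta}$ maps a neighborhood of it into a smaller ball.

\subsection{Boundary values}

\begin{proposition}\label{boundary}
Let $\varphi\in C^r(M,\g)$ with $\|\varphi\|_0<\delta$, and suppose that $E_{B_\varphi}$ is free. Then $R_\theta e^\varphi A$ has a free maximal invariant section for Lebesgue almost every $\theta\in(-2\eta,2\eta)$.
\end{proposition}

\begin{proof}
Write $A_z=R_ze^\varphi A$. Since $e^\varphi A$ has values in $G$, Lemma \ref{attracting} applies to $A_z$ whenever $\operatorname{Im}z>0$. It gives $Z(z,x)$, bounded and holomorphic in $z$, with graph $E(z,x)$. By the theorems of Fatou and Fubini, for almost every real $\theta$ the limit
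$$E(\theta,x)=\lim_{t\downarrow0}E(\theta+it,x)\in Y^+$$
exists for $\mu$-almost every $x$. It is an invariant section of $A_\theta$. By dominated convergence,
$$\int J(A_\theta(x),E(\theta,x))\,d\mu=\lim_{t\downarrow0}L_p(A_{\theta+it}).$$
A subharmonic function $u$ on $\C$ satisfies $\limsup_{t\downarrow0}u(\theta+it)=u(\theta)$, because a segment is non-thin at its endpoints \cite[Theorem 3.8.3]{R}. So the limit is $L_p(A_\theta)$, and $E(\theta,\cdot)$ is maximal.

Now fix $(y_1,\dots,y_N)$ for which the tuple \eqref{tuple} of $A_{i\eta}=B_\varphi$ is not special. Let $e_j(z)$ be the exterior product of the columns of
$$H^{A_z}_{y_j,y_1}\begin{pmatrix}I_p\\Z(z,y_j)\end{pmatrix}.$$
It is bounded and holomorphic on the half-disc $\{|z|<2\eta,\ \operatorname{Im}z>0\}$. Choose a multihomogeneous polynomial $P$ in the Pl\"ucker coordinates that vanishes on all special tuples, but not at $(e_j(i\eta))_j$. Then $P(e_1(z),\dots,e_N(z))$ is a bounded holomorphic function that is not identically zero. By the uniqueness theorem of F. and M. Riesz, its boundary values are non-zero almost everywhere.

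Thus, for $\mu^{(N)}$-almost every $(y_j)$, the tuple \eqref{tuple} of $E(\theta,\cdot)$ is non-special for almost every $\theta$. Fubini's theorem completes the proof.
\end{proof}

\section{Destroying rigidity}\label{break}

For $y=(y_1,\dots,y_N)$ in an element of $\xi$ and $\varphi\in C^r(M,\g_\C)$ with $\|\varphi\|_0<\delta$, put
$$\Phi_y(\varphi)=\big(H^{B_\varphi}_{y_j,y_1}E_{B_\varphi}(y_j)\big)_{1\le j\le N}.$$
This is continuous in $\varphi$, and holomorphic on finite-dimensional complex affine subspaces.

\subsection{A local perturbation}
Fix a countable family of $C^r$ functions $M\to[0,1]$ with the following property. For every $w\in M$ and every small $\rho>0$, one of them equals $1$ at $w$, is supported in the ball $B(w,\rho)$, and has Lipschitz constant $O(1/\rho)$. For a subshift take indicators of cylinders. Let $V\subset C^r(M,\g)$ be spanned by their products with constant elements of $\g$.

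The use of slow recurrence to perturb at a recurrent point follows \cite{ASV}.

\begin{lemma}\label{local}
Let $y$ satisfy the conclusions of Lemma \ref{recurrence}, and let $\varphi\in C^r(M,\g)$ with $\|\varphi\|_0<\delta$. There is $\psi\in V\otimes\C$ such that $\|\varphi+\psi\|_0<\delta$ and $\Phi_y(\varphi+\psi)$ is not special.
\end{lemma}

\begin{proof}
Let $w_j=f^{-1}y_j$, and take $X_1,\dots,X_N\in\g_\C$ of norm less than $\delta-\|\varphi\|_0$. Let $\psi_\rho=\sum_j\beta_jX_j$, where $\beta_j$ is a function of our family for $w_j$ and $\rho$. For small $\rho$ the supports are disjoint, so $\|\varphi+\psi_\rho\|_0<\delta$. Write $B=B_\varphi$ and $B'=B_{\varphi+\psi_\rho}$. We compute the limit of $\Phi_y(\varphi+\psi_\rho)$ as $\rho\to0$.

None of the points $f^{-n}w_j$, $n\ge1$, is one of $w_1,\dots,w_N$. So for each $n$ the cocycles $B$ and $B'$ agree at $f^{-1}w_j,\dots,f^{-n}w_j$ once $\rho$ is small. By Lemma \ref{attracting}, $E_{B'}(w_j)\to E_B(w_j)$. Applying $B'(w_j)$, we get
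$$E_{B'}(y_j)\to g_jE_B(y_j),\qquad g_j=R_{i\eta}\,e^{\varphi(w_j)+X_j}e^{-\varphi(w_j)}\,R_{i\eta}^{-1}.$$

Let $n(\rho)$ be the first $n\ge0$ for which some $f^ny_i$ lies in some $B(w_j,\rho)$. By Lemma \ref{recurrence}, $n(\rho)/\log(1/\rho)\to\infty$. The products of length $n(\rho)$ starting at the points $y_i$ are the same for $B$ and $B'$. Also $B'\in\cN$ and $|B'|_\alpha=O(1/\rho)$. So \eqref{tail} gives
$$\|H^{B'}_{y_j,y_1}-H^B_{y_j,y_1}\|=O\big(\rho^{-1}e^{-\gamma n(\rho)}\big)\to0 .$$

Therefore $\Phi_y(\varphi+\psi_\rho)$ tends to $(H^B_{y_j,y_1}g_jE_B(y_j))_j$. As the $X_j$ vary, the $g_j$ independently cover neighborhoods of the identity in $G_\C$. So these limits cover an open subset of $(Y^+)^N$. Choose the $X_j$ so that the limit is not special, and then take $\rho$ small.
\end{proof}

\subsection{Generic sections are free}
The perturbation in Lemma \ref{local} is complex, depends on $y$, and is not $C^r$-small. Analyticity removes these three defects.

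\begin{proposition}\label{generic}
The section $E_{B_\varphi}$ is free for a residual set of $\varphi$ in $\{\varphi\in C^r(M,\g):\|\varphi\|_0<\delta\}$.
\end{proposition}

\begin{proof}
Let $u(\varphi)=\mu^{(N)}\{y:\Phi_y(\varphi)\text{ is special}\}$. The special set is closed and each $\Phi_y$ is continuous, so $u$ is upper semicontinuous by Fatou's lemma. It suffices to show that the open set $\{u<\varepsilon\}$ is dense for every $\varepsilon>0$.

Fix $\varphi$, and write $V$ as an increasing union of finite-dimensional spaces $V_k$. Let $\Omega_k$ be the set of $y$ for which the conclusion of Lemma \ref{local} holds with some $\psi\in V_k\otimes\C$. It is measurable, since $\psi$ may be taken in a countable dense set. By the lemma, $\mu^{(N)}(\Omega_k)>1-\varepsilon$ for some $k$.

For $y\in\Omega_k$, the map $\psi\mapsto\Phi_y(\varphi+\psi)$ is holomorphic on the convex open set $\{\psi\in V_k\otimes\C:\|\varphi+\psi\|_0<\delta\}$. The preimage of the special set is a proper analytic subset. It therefore meets the real subspace $V_k$ in a set of Lebesgue measure zero. By Fubini's theorem, $u(\varphi+\psi)<\varepsilon$ for almost every small $\psi\in V_k$.
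\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
Let $A$ be bunched. By Proposition \ref{generic} and Baire's theorem, there is an arbitrarily $C^r$-small $\varphi:M\to\g$ such that $E_{B_\varphi}$ is free. By Proposition \ref{boundary}, there is an arbitrarily small real $\theta$ such that $R_\theta e^\varphi A\in C^r(M,G)$ has a free maximal section. By Proposition \ref{dich}, this cocycle is an interior point of $\{\lambda_p>\lambda_{p+1}\}$. This proves the second item.

Since the exponents add up to zero, $\lambda_p>\lambda_{p+1}$ implies $\lambda_1>0$. Let $\mathcal U\subset C^r(M,G)$ be a non-empty open set. Either $\lambda_1>0$ on all of $\mathcal U$, or $\mathcal U$ contains a cocycle whose exponents all vanish. Such a cocycle is bunched, and the second item applies to it. In both cases $\mathcal U$ meets the interior of $\{\lambda_1>0\}$. This proves the first item. \qed

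\section{Proof of Theorems \ref{zero} and \ref{schr} and Corollary \ref{twin}}\label{others}

\begin{proof}[Proof of Theorem \ref{zero}]
Using long stays near an elliptic matrix to cancel growth is a known device; compare \cite{FaK}. Let $\mathcal M$ be the space of $f$-invariant probabilities. The integrated top exponent is upper semicontinuous on $\mathcal M\times\mathcal E$, so its zero set is a $G_\delta$. We show that it is dense.

Fix $(\nu,A)$ and a small $\theta_0>0$. Let $A_\theta$ be $A$ followed by the rotation of angle $\theta$. If $\tilde A(x):\R\to\R$ lifts the action of $A(x)$ on the circle of rays $\R/2\pi\mathbb Z$, then $\tilde A(x)+\theta$ lifts that of $A_\theta(x)$. As $A(0)$ is elliptic, $\tilde A(0)$ is smoothly conjugate to a translation. So $\tilde A(0)+\theta_0$ has a strictly larger translation number, and for some $j$
$$(\tilde A(0)+\theta_0)^j>\tilde A(0)^j+2\pi\quad\text{on }\R .$$
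The corresponding inequality holds along every orbit segment of length $j$ that is close enough to $0$.

By specification, $\nu$ is approximated by measures on periodic orbits that contain such a segment. Take one of these orbits, and let $F_\theta$ be the composition of the lifts $\tilde A(x)+\theta$ around it. The lifts are increasing and commute with translation by $2\pi$, so $F_{\theta_0}\ge F_0+2\pi$. Hence for some $\theta\in[0,\theta_0]$ the translation number of $F_\theta$ is not in $\pi\mathbb Z$. The return matrix of $A_\theta$ is then elliptic, and its exponent is zero. This proves density.

Both factors are Polish spaces. By the Kuratowski--Ulam theorem, for a generic $\nu\in\mathcal M$ the exponent vanishes on a residual subset of $\mathcal E$. By K. Sigmund's theorem \cite{S}, a generic $\nu$ is ergodic, non-atomic and fully supported, and has zero entropy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{schr}]
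Let $f$ be the shift on $M=[-c,c]^{\mathbb Z}$, let $\mu$ be the law of the potential, and let
$$A_z(x)=\begin{pmatrix}z-x_0&-1\\1&0\end{pmatrix}.$$
Let $\xi$ be the partition according to $(x_n)_{n\ge0}$. Non-determinism says that $f\xi\ne\xi$ mod $0$. As in the proof of Lemma \ref{partition}, the conditional measures are then non-atomic.

The cocycles $A_z$ are $\xi$-measurable, so we can take all holonomies equal to the identity. Lemma \ref{IP} then follows directly from Theorem \ref{ledrappier}. The proofs of Lemma \ref{closed} and Proposition \ref{dich} apply unchanged within the family $A_z$, with $p=q=1$ and $N=2$. It remains to find a free maximal section for almost every real energy.

We use standard Weyl theory \cite[Chapter 2]{T}. For $\operatorname{Im}z>0$, let $u$ be a non-zero solution of $u_{n+1}+u_{n-1}+x_nu_n=zu_n$ that is square summable at $-\infty$. The line $E(z,x)$ spanned by $(u_0,u_{-1})$ is the unstable direction of $A_z$. The Weyl function $-u_{-1}/u_0$ is holomorphic, takes values in the upper half-plane, and determines $(x_n)_{n<0}$. A M\"obius map makes it bounded. So, as in Proposition \ref{boundary}, the boundary value $E(\theta,\cdot)$ is a maximal invariant section for almost every $\theta\in\R$.

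For $\mu^{(2)}$-almost every $(x,y)$ the negative coordinates of $x$ and $y$ do not all agree, so their Weyl functions differ. By the Riesz uniqueness theorem, $E(\theta,x)\ne E(\theta,y)$ for almost every $\theta$. By Fubini's theorem, $E(\theta,\cdot)$ is free for almost every $\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{twin}]
As in \cite{HHTU}, the circle fibers carry no entropy. By the Ledrappier--Walters formula \cite{LW}, the ergodic maximizing measures of the extension are the ergodic lifts of those of $f$. Intersect the $k$ open and dense sets given by Theorem \ref{main}. When $\lambda_1>0$, an ergodic measure has exactly two ergodic lifts. They are carried by the two Oseledets directions, and their fiber exponents are $-2\lambda_1$ and $2\lambda_1$.
\end{proof}

\section{Questions and Remarks}\label{questions}

\subsection{Other groups}
Proposition \ref{dich} holds for bunched cocycles in $SL(d,\C)$. The restriction on $G$ comes from Section \ref{complex}, where an arbitrarily small complex rotation creates a dominated splitting. We know no substitute for this in general.

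\begin{question}
Does the first item of Theorem \ref{main} hold for $SL(2,\C)$, or for $SL(3,\R)$?
\end{question}

\subsection{The smallest positive exponent}
Bunching costs nothing in the first item of Theorem \ref{main}, because cocycles with zero exponents are bunched. This is no longer true if only the middle exponents vanish.

\begin{question}
Over a measure of positive entropy, do the symplectic cocycles without zero exponents contain an open and dense set?
\end{question}

\subsection{Nonlinear fibers}
The dichotomy of \cite{HHTU} concerns general circle diffeomorphisms over a measure with product structure. Theorem \ref{main} allows any measure of positive entropy, but only projective fiber maps.

\begin{question}
Fix an ergodic measure of positive entropy. For a generic smooth skew product with circle fibers, do all its ergodic lifts have non-zero fiber exponent?
\end{question}

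\end{document}
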